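\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{section}

\newcommand\bq{\mathbb Q}
\newcommand\bz{\mathbb Z}
\newcommand\br{\mathbb R}
\newcommand\qbar{\overline{\mathbb Q}}
\DeclareMathOperator\cl{Cl}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\res{Res}
\DeclareMathOperator\num{num}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\ord{ord}

\title{Class groups of large rank in every degree}
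\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve Nakano's lower bound $r_2+1$ for the $n$-rank of class groups, for every $n$ and in every signature of degree at least $3$. For fields that are totally real or have at most one real place, the improvement tends to infinity with the degree, uniformly in $n$. In small degree we obtain, for example, infinitely many cubic fields of $n$-rank at least $3$ and quintic fields of $n$-rank at least $6$. It follows that for every odd prime $p$, infinite $p$-class field towers occur in every degree at least $4$. The fields come from polynomials $f$ for which $f(f-1)$ has many rational roots.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

This paper concerns the number of independent elements of order $n$ that one can force into the class group of a number field of given degree. Write $\cl(K)$ for the class group of $K$, and $\rk_n \cl(K)$ for the largest $r$ such that $\cl(K)$ contains $(\bz/n\bz)^r$. A folklore conjecture predicts that $\rk_n\cl(K)$ is unbounded in every degree $d>1$; see \cite{GL:survey}. This is true when $n$ divides $d$ \cite{Brumer}, but for general $n$ one has only explicit lower bounds.

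The standard bound dates from 1985. Building on \cite{AI}, Nakano \cite{Nakano85} showed that for every $n \geq 2$ and every signature $(r_1,r_2)$ of degree at least $2$, infinitely many fields of that signature satisfy
\begin{equation}
\label{equation:nakano}
\rk_n \cl(K) \geq r_2+1.
\end{equation}
For general $n$ this had been improved only in the seven signatures listed in Remark~\ref{remark:earlier-bounds}. Our first result, and the simplest to prove, improves it in all signatures other than the two quadratic ones.

\begin{theorem}
\label{theorem:every-signature}
Let $n \geq 2$, and let $r_1,r_2 \geq 0$ satisfy $r_1+2r_2 \geq 3$. There are infinitely many number fields $K$ of signature $(r_1,r_2)$ with $\rk_n\cl(K) \geq r_2+2$.
\end{theorem}

The largest ranks in a given degree come from taking $r_2$ maximal. In that signature, and for totally real fields, we can go much further.

\begin{theorem}
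\label{theorem:main}
Let $n \geq 2$ and $d = r_1+2r_2 \geq 3$, and suppose $r_1 \leq 1$ or $r_2=0$. There are infinitely many number fields $K$ of signature $(r_1,r_2)$ with
\[
\rk_n\cl(K) \geq r_2+e(d),
\]
where one may take
\begin{enumerate}
\item $e(d)=d-1$ if $d \leq 10$ or $d=12$;
\item $e(d)=4$ if $d \geq 5$;
\item $e(d) = c_0\dfrac{\log d}{\log\log d\,\log\log\log d}$ if $d \geq d_0$.
\end{enumerate}
The constants $c_0>0$ and $d_0$ are absolute. In particular, they do not depend on $n$.
\end{theorem}

These ranks are large enough for the Golod--Shafarevich criterion from degree $4$ onward.

\begin{corollary}
\label{corollary:towers}
For every odd prime $p$ and every $d \geq 4$, infinitely many number fields of degree $d$ have an infinite $p$-class field tower.
\end{corollary}

Both theorems are deduced from a criterion involving a single polynomial, which serves for all $n$ at once. For nonconstant $f \in \bq[x]$, let $\nu(f)$ be the number of distinct monic irreducible factors of $f(f-1)$ in $\bq[x]$.

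\begin{theorem}
\label{theorem:criterion}
Let $f \in \bq[x]$ have degree $d \geq 2$. Suppose that for some $u_0 \in \br \setminus [0,1]$ the polynomial $f-u_0$ is separable, with $r_1$ real roots and $r_2$ pairs of non-real roots. Then for every $n \geq 2$ there are infinitely many number fields $K$ of signature $(r_1,r_2)$ with
\[
\rk_n \cl(K) \geq r_2+\nu(f)-d-1.
\]
These fields can be chosen linearly disjoint from any given number field.
\end{theorem}

Nakano's bound corresponds to $\nu(f)=d+2$, which is easy to arrange. The largest possible value is $\nu(f)=2d$. It is attained exactly when the roots of $f$ and $f-1$ form an ideal solution of the Prouhet--Tarry--Escott problem with distinct entries. Such solutions are known only for $d \leq 10$ and $d=12$. Most of our work goes into the following substitute, which holds in all large degrees.

\begin{theorem}
\label{theorem:split-polynomials}
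There is an absolute constant $c_1>0$ with the following property. For every sufficiently large $d$ there is a polynomial $f \in \bq[x]$ of degree $d$, with $d$ distinct rational roots, such that $f-1$ has at least
\[
c_1\frac{\log d}{\log\log d\,\log\log\log d}
\]
distinct rational roots.
\end{theorem}

We next place these results among earlier ones.

\begin{remark}
\label{remark:earlier-bounds}
According to the account in \cite{GG}, the previous improvements of \eqref{equation:nakano} for general $n$ are the following. Yamamoto \cite{Yamamoto} obtained rank $4$ in signature $(0,2)$, and Nakano \cite{Nakano86} obtained rank $2$ in signature $(3,0)$. J.~Gillibert and P.~Gillibert \cite{GG} obtained rank $d-1$ in the signatures $(4,0)$, $(6,0)$, $(0,3)$, $(0,4)$ and $(0,6)$, for all $n$ prime to $6$ and in some cases for more $n$. Here is the resulting comparison in small degree.
\begin{center}
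\begin{tabular}{|l|c|c|c|c|c|c|c|c|c|c|}
\hline
degree $d$ & 3 & 4 & 5 & 6 & 7 & 8 & 9 & 10 & 11 & 12 \\ \hline
Nakano's bound & 2 & 3 & 3 & 4 & 4 & 5 & 5 & 6 & 6 & 7 \\ \hline
previous record for general $n$ & 2 & 4 & 3 & 5 & 4 & 7 & 5 & 6 & 6 & 11 \\ \hline
Theorem~\ref{theorem:main} & 3 & 5 & 6 & 8 & 9 & 11 & 12 & 14 & 9 & 17 \\ \hline
\end{tabular}
\end{center}
For large $p$, these earlier bounds meet the Golod--Shafarevich criterion only when $d=8$, $d=12$ or $d \geq 14$.
\end{remark}

\begin{remark}
The passage from torsion in Jacobians to class groups by Hilbert's irreducibility theorem is due to Levin \cite{Levin} and Gillibert--Levin \cite{GL}. Those papers and Bilu--Gillibert \cite{BG} also show how a totally ramified rational fibre takes care of the bad primes. Theorem~\ref{theorem:criterion} is an application of that method to the curve $s^N=f(x)/(f(x)-1)$, and we include a full proof for convenience.

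The closest precedent for this curve is \cite[\S2]{GG}. There the zeros and poles of the right-hand side are two orbits of a finite subgroup of $\mathrm{PGL}_2(\bq)$, which confines the construction to $d \in \{2,3,4,6,8,12\}$. We use no group action. Instead we take two fibres of a polynomial, so that a totally ramified fibre is always available.
\end{remark}

\begin{remark}
We do not prove any new case of the folklore conjecture, and for $d=2$ we only recover Yamamoto's bounds. Moreover, better results are known when $n$ is small compared with $d$. Levin \cite{Levin} obtains rank at least $\lfloor (d+1)/2\rfloor+d/(n-1)-n$ when $d>(n-1)^2$, which is stronger than Theorem~\ref{theorem:main} if $n$ is fixed and $d\to\infty$. There are also larger records for particular small $n$ and $d$; see \cite{GL:survey}. Our bounds are of interest because they hold for all $n$ in a fixed degree.
\end{remark}

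\subsection{Overview}
In \S\ref{section:criterion} we prove Theorem~\ref{theorem:criterion}. In \S\ref{section:direct} we write down polynomials by hand, which gives Theorem~\ref{theorem:every-signature}, the first two parts of Theorem~\ref{theorem:main}, and Corollary~\ref{corollary:towers}. The remaining sections prove Theorem~\ref{theorem:split-polynomials}. We explain the plan informally in \S\ref{section:idea}. Its three ingredients are built in \S\ref{section:switching}, \S\ref{section:fractions} and \S\ref{section:approximate}. They are combined in \S\ref{section:conclusion}, which ends with examples.

\subsection{Notation}
For a finite set $A \subset \bq$, put $f_A(x) := \prod_{a \in A}(x-a)$. Numerators and denominators refer to lowest terms, and $\num(a)$ is the absolute value of the numerator of $a$. The letters $p,q,\ell$ denote primes. We write $\varphi$ for Euler's function and $\tau$ for the divisor function. An interval of length $\lambda$ contains
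\begin{equation}
\label{equation:coprime-count}
\lambda\,\varphi(m)/m+O(\tau(m))
\end{equation}
integers prime to $m$. All constants implied by $O$ and $\ll$ are absolute.

\section{From polynomials to class groups}
\label{section:criterion}

In this section we prove Theorem~\ref{theorem:criterion}. We need Hilbert's irreducibility theorem in the following form \cite[\S\S3.2--3.5]{Serre}. Let $k$ be a number field and $S$ a finite set of primes. Given finitely many irreducible polynomials over $k(s)$, the set of $s_0 \in \bq$ at which they all remain irreducible over $k$ is dense in $\br \times \prod_{p \in S}\bq_p$.

\begin{notation}
\label{notation:criterion}
Fix $f$ and $n$ as in Theorem~\ref{theorem:criterion}. Let $g_1,\dots,g_\nu$ be the monic irreducible factors of $f(f-1)$, and write $g^e := \prod_i g_i^{e_i}$ for $e \in \bz^\nu$. Set
\[
\Lambda := \Big\{e \in \bz^\nu : \sum_i e_i \deg g_i=0\Big\}, \qquad t := \frac{f}{f-1}=g^m.
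\]
Then $m \in \Lambda$ and all $m_i$ are nonzero. Put $N := n\prod_i |m_i|$.

The vector $m$ is primitive. Indeed, if $t=h^\ell$ with $h \in \bq(x)$, then $t-1=\prod_{\zeta^\ell=1}(h-\zeta)$ has at least $\ell$ distinct zeros on $\mathbb P^1(\qbar)$, whereas $t-1=1/(f-1)$ vanishes only at $\infty$. We may therefore extend $m$ to a basis $m,e^{(1)},\dots,e^{(\nu-2)}$ of $\Lambda$. For $c \in \bz^{\nu-2}$, put $\gamma_c := g^{\sum_i c_i e^{(i)}} \in \bq(x)$.
\end{notation}

We first check that the $\gamma_c$ remain independent after we adjoin an $N$th root of $t$.

\begin{lemma}
\label{lemma:independence}
Let $s^N=t$. Then $[\qbar(x,s):\qbar(s)]=d$. If $\ell \mid n$ and $c \notin \ell\bz^{\nu-2}$, then $\gamma_c$ is not an $\ell$th power in $\qbar(x,s)$.
\end{lemma}
\begin{proof}
Since $m$ is primitive, $t$ is not a proper power in $\qbar(x)$. So $\qbar(x,s)/\qbar(x)$ is cyclic of degree $N$. As $[\qbar(x):\qbar(t)]=d$ and $[\qbar(s):\qbar(t)]=N$, the first claim follows.

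Suppose $\gamma_c$ is an $\ell$th power in $\qbar(x,s)$. By Kummer theory, $\gamma_c t^{-b}$ is an $\ell$th power in $\qbar(x)$ for some integer $b$. Then $\sum_i c_ie^{(i)}-bm$ lies in $\ell\bz^\nu \cap \Lambda=\ell\Lambda$, which forces $c \in \ell\bz^{\nu-2}$.
\end{proof}

Let $S$ consist of the primes that divide the denominator of a coefficient of some $g_i$, or the numerator of some resultant $\res(g_i,g_{i'})$ with $i \neq i'$. For $s_0 \in \bq \setminus \{0,\pm1\}$, put
\[
u := \frac{s_0^N}{s_0^N-1}.
\]
Let $\theta$ be a root of $f-u$, and let $K := \bq(\theta)$. Thus $t(\theta)=s_0^N$.

\begin{lemma}
\label{lemma:nth-powers}
If $s_0$ is close enough to $1$ in $\bq_p$ for each $p \in S$, then every $\gamma_c(\theta)$ generates the $n$th power of a fractional ideal of $K$.
\end{lemma}
\begin{proof}
Let $v$ be the normalized valuation at a prime of $K$ above $p$. Call $\theta$ \emph{large} if its $v$-adic absolute value exceeds that of every root of $f(f-1)$. In that case $v(g_i(\theta))=\deg g_i \cdot v(\theta)$ for all $i$, so $v(g^e(\theta))=0$ for all $e \in \Lambda$.

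If $p \in S$, then $|f(\theta)|_p=|u|_p$ tends to infinity as $s_0 \to 1$, so $\theta$ is large. If $p \notin S$ and $v(\theta)<0$, then $\theta$ is again large.

Finally, suppose $p \notin S$ and $v(\theta) \geq 0$. All $g_i(\theta)$ are integral at $v$. Since the resultants are units at $v$, at most one $g_i(\theta)$ is not a unit. For that index, $m_i\,v(g_i(\theta))=v(t(\theta))=N\,v(s_0)$. Hence $n$ divides $v(g_i(\theta))$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:criterion}}
Choose an integer $w \geq 1$ divisible by the order of every root of unity of degree at most $d$. Let $k$ be any number field containing the $wn$th roots of unity. By Lemma~\ref{lemma:independence}, for $\ell \mid n$ and $c \notin \ell\bz^{\nu-2}$, the field $k(x,s,\gamma_c^{1/\ell})$ has degree $d\ell$ over $k(s)$. Only the class of $c$ modulo $\ell$ matters, so there are finitely many such fields. Note also that $u_0/(u_0-1)$ is positive and different from $1$.

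By Hilbert's theorem we can choose $s_0 \in \bq$ with the following properties.
\begin{itemize}
\item The number $u$ is so close to $u_0$ that $f-u$ has $r_1$ real roots.
\item Lemma~\ref{lemma:nth-powers} applies.
\item The polynomial $f-u$ is irreducible over $k$.
\item For $\ell \mid n$ and $c \notin \ell\bz^{\nu-2}$, the element $\gamma_c(\theta)$ is not an $\ell$th power in $k(\theta)$.
\end{itemize}
Then $K$ has signature $(r_1,r_2)$ and is linearly disjoint from $k$.

Let $\mu_K$ be the group of roots of unity in $K$. We claim that $c \mapsto \gamma_c(\theta)$ induces an injection
\[
\iota\colon (\bz/n\bz)^{\nu-2} \to K^\times/\mu_K K^{\times n}.
\]
Otherwise the kernel has an element of prime order $\ell$. This gives $c \notin \ell\bz^{\nu-2}$ and $\beta \in K^\times$ with $\gamma_c(\theta)^{n/\ell} \in \mu_K\beta^n$. Then $\gamma_c(\theta)/\beta^\ell$ lies in $\mu_K$, and so is an $\ell$th power in $k$. This contradicts the choice of $s_0$.

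By Lemma~\ref{lemma:nth-powers} we can write $(\gamma_c(\theta))=\mathfrak a_c^n$. The map $c \mapsto [\mathfrak a_c]$ is a homomorphism $\psi\colon(\bz/n\bz)^{\nu-2} \to \cl(K)$. Now $\iota$ embeds $\ker\psi$ in the image of the unit group. By Dirichlet's theorem, $\ker \psi$ can therefore be generated by $r_1+r_2-1$ elements. By Smith normal form, the image of $\psi$ has $n$-rank at least
\[
(\nu-2)-(r_1+r_2-1)=r_2+\nu-d-1.
\]
Finally, we may enlarge $k$ to contain any given number field, as well as all conjugates of the fields already constructed. So we obtain infinitely many non-isomorphic fields $K$. \qed

\section{Direct constructions}
\label{section:direct}

We begin by recording which signatures a polynomial with real roots provides.

\begin{lemma}
\label{lemma:signatures}
Let $f \in \br[x]$ have degree $d \geq 2$ and $d$ distinct real roots. The hypothesis on $f-u_0$ in Theorem~\ref{theorem:criterion} can be met whenever $r_2=0$ or $r_1 \leq 1$. If the critical values of $f$ are pairwise distinct, it can be met for every signature of degree $d$.
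\end{lemma}
\begin{proof}
For $u_0<0$ close to $0$, all roots of $f-u_0$ are real. For $|u_0|$ large and of a suitable sign, at most one is real.

Now suppose the critical values are distinct. The local minimum values of $f$ are negative and its local maximum values are positive. So as $u_0$ decreases from $0$ to $-\infty$, the number of real roots drops by $2$ at a time, from $d$ to a number at most $2$. This covers all signatures with $r_1 \geq 1$, and $r_1=0$ was treated above.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:every-signature}}
Let $d=r_1+2r_2$. Having distinct critical values is a nonempty Zariski open condition. So we can choose distinct real numbers $a_1,\dots,a_d$ for which $F:=\prod_i(x-a_i)$ has distinct critical values. Choose real numbers $b_1 \neq b_2$ such that $F(b_1)=F(b_2)$ is nonzero and is not a critical value.

The equality $F(b_1)=F(b_2)$ says that
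\[
\frac{b_1-a_d}{b_2-a_d}=\prod_{i<d}\frac{b_2-a_i}{b_1-a_i},
\]
and this determines $a_d$ as a rational function of the other variables. We can therefore perturb all the $a_i$ and $b_i$ to rational numbers, keeping the equality and all the open conditions above.

Put $f := F/F(b_1)$. Then $f-1$ is separable of degree $d \geq 3$ and has two rational roots, so it has at least three irreducible factors. Hence $\nu(f) \geq d+3$, and we conclude by Lemma~\ref{lemma:signatures} and Theorem~\ref{theorem:criterion}. \qed

\subsection{Proof of Theorem~\ref{theorem:main}(1)}
\label{subsection:pte}
The following are known ideal solutions of the Prouhet--Tarry--Escott problem. See \cite[Chapter 11]{Borwein} and \cite{BLP} for their history.
\begin{center}
\begin{tabular}{|c|l|l|}
\hline
$d$ & $A$ & $A'$ \\ \hline
3 & $1,5,6$ & $2,3,7$ \\
4 & $0,4,7,11$ & $1,2,9,10$ \\
5 & $0,6,8,17,19$ & $1,3,12,14,20$ \\
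6 & $0,5,6,16,17,22$ & $1,2,10,12,20,21$ \\
7 & $0,18,19,50,56,79,81$ & $1,11,30,39,68,70,84$ \\
8 & $\pm2,\pm16,\pm21,\pm25$ & $\pm5,\pm14,\pm23,\pm24$ \\
9 & $-98,-82,-58,-34,13,16,69,75,99$ & $-A$ \\
10 & $\pm99,\pm100,\pm188,\pm301,\pm313$ & $\pm71,\pm131,\pm180,\pm307,\pm308$ \\
12 & $\pm22,\pm61,\pm86,\pm127,\pm140,\pm151$ & $\pm35,\pm47,\pm94,\pm121,\pm146,\pm148$ \\ \hline
\end{tabular}
\end{center}
In each row $f_A-f_{A'}$ is a nonzero constant $C$. So $f := f_A/C$ has $\nu(f)=2d$, and Lemma~\ref{lemma:signatures} and Theorem~\ref{theorem:criterion} apply. \qed

\subsection{Proof of Theorem~\ref{theorem:main}(2)}
By part (1) we may assume $d \geq 9$. Write $d=d'+4k$ with $d' \in \{0,5,6,7\}$ and $k \geq 0$. We choose a set $A$ of size $d'$ and a set $B$ of size $4$ as follows. If $d'=0$, take $A=\emptyset$ and $B=\{\pm1,\pm2\}$. If $d'=5,6,7$, take $A$ from the table, and take $B \subset A'$ to be
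\[
\{1,3,12,14\}, \qquad \{1,2,20,21\}, \qquad \{1,30,39,68\}
\]
respectively. In each case $f_A$ is a nonzero constant on $B$, and $B=\{z\pm\beta_1,z\pm\beta_2\}$ for some $z,\beta_1,\beta_2 \in \bq$.

The circle $\alpha_1^2+\alpha_2^2=\beta_1^2+\beta_2^2$ has infinitely many rational points. For each of them, the quartic
\[
\big((x-z)^2-\alpha_1^2\big)\big((x-z)^2-\alpha_2^2\big)
\]
takes the value $(\beta_1^2-\alpha_1^2)(\alpha_1^2-\beta_2^2)$ at all four points of $B$. Multiply $f_A$ by $k$ such quartics, chosen so that all roots are distinct and lie outside $B$. After rescaling, we obtain $f$ of degree $d$ with $d$ distinct rational roots and with $f=1$ on $B$.

By Rolle's theorem $f'$ has simple roots, so the roots of $f-1$ have multiplicity at most $2$. As $d \geq 9$, the polynomial $f-1$ has a root outside $B$. Hence $\nu(f) \geq d+5$, and we conclude as before. \qed

\subsection{Proof of Corollary~\ref{corollary:towers}}
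The Golod--Shafarevich criterion \cite{Roquette} says that a number field $K$ without a primitive $p$th root of unity has an infinite $p$-class field tower as soon as
\[
\rk_p\cl(K) \geq 2+2\sqrt{r_1+r_2}.
\]
Take the fields constructed above with $n=p$ and $r_1 \leq 1$, linearly disjoint from $\bq(\zeta_p)$. Then $r_1+r_2=\lceil d/2\rceil$. For $d=4$ the rank is at least $5>2+2\sqrt2$. For $d \geq 5$ it is at least $\lfloor d/2\rfloor+4 \geq \lceil d/2\rceil+3 \geq 2+2\sqrt{\lceil d/2\rceil}$. \qed

\section{The idea in large degree}
\label{section:idea}

This section motivates the proof of Theorem~\ref{theorem:split-polynomials} and is not used in it. Let $B=\{0,1,\dots,j-1\}$. We seek a set $A$ of $d$ rational numbers such that $f_A$ is constant on $B$. Equivalently, $f_A$ should descend to the singular curve obtained from the affine line by gluing $B$ to one point. This is a relation among the points of $A$ in the torus $\mathbb G_m^B/\mathbb G_m$.

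Relations with coefficients $\pm1$ are plentiful. In \S\ref{section:switching} we construct rational functions $R$ of degree zero, with rational zeros and poles, whose values on $B$ agree except at one chosen point. At that point the value differs by a factor $-s/s'$, where $s$ and $s'$ range over a short interval. The difficulty is that a polynomial has no poles. We deal with this by arranging that all poles of these functions lie in a fixed periodic set $\Omega \subset \br$, while all their zeros lie outside it. If $A$ contains the points of $\Omega$ with small denominator, then $f_AR$ is again a polynomial with distinct rational roots. Setting aside flexible structure in advance like this is the absorption method of combinatorics \cite{RRS}.

Periodicity has a second use. A long stretch of $\Omega$ is nearly invariant under integer translation, so the numbers $f_A(b)$ already have nearly the same factorization. The functions $R$ can remove the remaining discrepancy at small primes (\S\ref{section:fractions}). They cannot reach the largest primes, so we balance those beforehand by adding further roots (\S\ref{section:approximate}). This last step is what limits $j$ to about $\log d$.

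\section{Switching sets}
\label{section:switching}

\begin{notation}
\label{notation:parameters}
Let $c>0$ be a small absolute constant, to be fixed in \S\ref{subsection:large-primes}. From now on $d$ is sufficiently large in terms of $c$. Put
\[
j := \left\lfloor \frac{c\log d}{\log\log d\,\log\log\log d}\right\rfloor, \qquad B := \{0,1,\dots,j-1\}.
\]
Let $M$ be the product of the first $\lceil 10\log j\rceil$ primes that are at least $5$. Then $M \geq 5^{10\log j}$ and $\log M \ll \log j\,\log\log j$. Hence
\begin{equation}
\label{equation:size-of-M}
j^{16} \leq M, \qquad (\log d)^{15} \leq M, \qquad M=d^{o(1)}, \qquad j\log M \ll c\log d.
\end{equation}
Finally, set $\sigma := M^3$ and $J := [\sigma,\sigma+M] \cap \bq$.
\end{notation}

Signed point sets with vanishing line sums are known in discrete tomography as switching components, and it is standard to find them by pigeonhole; see for instance \cite{MPS}. We need one whose first coordinates are all distinct. To get this, we apply pigeonhole inside a set used by Green and Ruzsa \cite{GR} in their work on the arithmetic Kakeya conjecture.

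\begin{lemma}
\label{lemma:switching-set}
There are a finite set $X \subset \bz^2$ and signs $\varepsilon\colon X \to \{\pm1\}$ with the following properties.
\begin{enumerate}
\item The origin lies in $X$ and has sign $+1$. The other points $(P,Q)$ of $X$ satisfy $0<P<M$ and $|Q|<M$, and their first coordinates are distinct.
\item For all integers $h,k$ with $0<|h|<j$, the signs of the points of $X$ on the line $P-hQ=k$ sum to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be the set of $(P,Q)$ with $0 \leq P,Q<M$ and $Q \equiv P^2 \bmod M$. It has $M$ points, with distinct first coordinates.

Fix $h$. If $p \mid M$ and $p \nmid h$, then $P-hP^2$ takes $(p+1)/2 \leq 3p/5$ values modulo $p$. As $h$ has at most $\log_2 j$ prime factors, the number of values of $P-hQ$ modulo $M$ on $Y$ is at most
\[
(3/5)^{10\log j-\log_2 j}M \leq M/j^4.
\]
Since $|P-hQ|<jM$, it takes at most $2M/j^3$ integer values. Letting $h$ vary, at most $4M/j^2$ of the lines in (2) meet $Y$.

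To each subset of $Y$ attach the list of its intersection numbers with these lines. There are at most $(M+1)^{4M/j^2}$ lists, and this is less than $2^M$. So two different subsets $Y_+$ and $Y_-$ have the same list. Give the points of $Y_+\setminus Y_-$ the sign $+1$, and those of $Y_-\setminus Y_+$ the sign $-1$. This signed set satisfies (2). To obtain (1), translate its leftmost point to the origin and change all signs if necessary.
\end{proof}

\begin{definition}
\label{definition:R}
Let $X^* := X \setminus \{(0,0)\}$. For $b \in B$, $\xi=(P,Q) \in X^*$, and $s \in J \cup -J$, put
\[
a(b,\xi,s) := b+\frac{P}{s+Q}, \qquad \Phi_{b,s}(x) := \prod_{\xi \in X^*}\big(x-a(b,\xi,s)\big)^{\varepsilon(\xi)}.
\]
For $s,s' \in J$, put $R_{b,s,s'} := \Phi_{b,s}/\Phi_{b,-s'}$. This function has equally many zeros and poles in $\bq$.
\end{definition}

\begin{lemma}
\label{lemma:values-of-R}
The function $R=R_{b,s,s'}$ is finite and nonzero on $B$. It takes a single value $\kappa$ on $B \setminus \{b\}$, and $R(b)=-\kappa s/s'$.
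\end{lemma}
\begin{proof}
For $s \in J \cup -J$, put $D(s) := \prod_{X^*}(s+Q)^{-\varepsilon}$. Then $\Phi_{b,s}(b)=C\,D(s)$, where $C=\prod_{X^*}(-P)^{\varepsilon}$ does not depend on $s$. For $0<|h|<j$ we have
\[
b+h-a(b,\xi,s)=\frac{hs-(P-hQ)}{s+Q},
\]
and this is nonzero because $|hs| \geq M^3$. By Lemma~\ref{lemma:switching-set}(2), the product of $(hs-(P-hQ))^{\varepsilon}$ over all of $X$ equals $1$. The origin contributes the factor $hs$, so $\Phi_{b,s}(b+h)=D(s)/(hs)$. Therefore, for $s,s' \in J$,
\[
R(b)=\frac{D(s)}{D(-s')}, \qquad R(b+h)=-\frac{s'}{s}\cdot\frac{D(s)}{D(-s')}. \qedhere
\]
\end{proof}

We now separate the zeros of these functions from their poles.

\begin{definition}
\label{definition:omega}
Let $\Omega$ be the set of $z \in \br$ such that $|\sigma z-k|<1/2$ for some integer $k$ that is congruent modulo $\sigma$ to $-\varepsilon(\xi)P$ for some $\xi=(P,Q) \in X^*$.
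\end{definition}

The set $\Omega$ is invariant under translation by $\bz$ and contains no integer. Each of its points is within $M^{-2}$ of an integer. Between two consecutive integers it consists of fewer than $M$ intervals, of total length $\mu := |X^*|/\sigma \leq M^{-2}$.

\begin{lemma}
\label{lemma:location}
The number $a(b,\xi,s)$ lies in $(-1,j)$ and determines the triple $(b,\xi,s)$. Its denominator is at most $2\num(s)$. Every pole of $R_{b,s,s'}$ lies in $\Omega$, and no zero does.
\end{lemma}
\begin{proof}
We have
\[
\left|\frac{\sigma P}{s+Q}-\sgn(s)P\right| \leq \frac{M\cdot 2M}{M^3-M}<\frac12.
\]
So the integer nearest to $\sigma a(b,\xi,s)$ is $\sigma b+\sgn(s)P$. Since $0<P<M$, this shows that $a(b,\xi,s) \in (-1,j)$, and that it determines $b$ and $P$. It then determines $\xi$, and hence $s$. If $s=\alpha/\beta$ in lowest terms, the denominator divides $\alpha+Q\beta$, and $|Q\beta| \leq |\alpha|$.

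The point $a(b,\xi,s)$ occurs in $R$ with exponent $\sgn(s)\varepsilon(\xi)$. Thus the nearest integer above is congruent to $-\varepsilon(\xi)P$ at a pole, and to $\varepsilon(\xi)P$ at a zero. The $2|X^*|$ residues $\pm P$ are distinct modulo $\sigma$, so the last claim follows.
\end{proof}

\section{Products of fractions in a short interval}
\label{section:fractions}

To apply many of the functions $R_{b,s,s'}$ at once, we need their parameters to be distinct and of small height. The next proposition shows which discrepancies can be removed in this way.

\begin{definition}
\label{definition:small}
Let $V$ be an integer with $d^{1/3} \leq V \leq d$, and put
\[
y := V/M^3, \qquad E := V^2/M^9.
\]
A positive rational number is \emph{$V$-small} if it has the form $\prod_{q \leq y}q^{e_q}$ with $|e_q| \leq E/q$ for all primes $q \leq y$.
\end{definition}

\begin{proposition}
\label{proposition:fractions}
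Every $V$-small number $\rho$ can be written as $\prod_i s_i/s_i'$, where the $s_i$ and $s_i'$ are pairwise distinct elements of $J$ with numerators at most $V/2$.
\end{proposition}
\begin{proof}
We first write $\rho$ as a product of ratios $k/(k-1)$ close to $1$. For an integer $m \geq 2$, the quotient $m/\lfloor m/2\rfloor$ equals $2$ if $m$ is even, and $2\cdot m/(m-1)$ if $m$ is odd. Apply this to $q,\lfloor q/2\rfloor,\lfloor q/4\rfloor,\dots$ for each prime $q \leq y$. We obtain
\[
\rho=\prod_{2 \leq m \leq y}\Big(\frac{m}{m-1}\Big)^{\alpha_m}.
\]
Here $|\alpha_2| \leq \sum_{q \leq y}E\log_2(q)/q \ll E(\log V)^2$. For $m \geq 3$ and each $i$, at most $2^i$ primes satisfy $\lfloor q/2^i\rfloor=m$, and each has $|e_q| \leq E/(2^im)$. Hence $|\alpha_m| \ll E(\log V)/m$.

Let $k_0 := 4M^2$. The ratio $m/(m-1)$ is the product of $k/(k-1)$ over $(m-1)k_0<k \leq mk_0$. Therefore
\[
\rho=\prod_{k_0<k \leq k_0y}\Big(\frac{k}{k-1}\Big)^{\beta_k}, \qquad |\beta_k| \ll \frac{k_0E(\log V)^2}{k}.
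\]

Next we form a multigraph whose vertices are the positive integers up to $V/2$. For each $k$ above we have $V/(4k) \geq M/16$. By Chebyshev's estimates, there are $\gg V/(k\log V)$ primes $p$ in $(V/(4k),V/(2k)]$. Draw $|\beta_k|$ edges for this $k$, each joining $kp$ to $(k-1)p$ for one such $p$, and spread them as evenly as possible over these primes. Each pair $(k,p)$ then receives
\[
\ll 1+k_0E(\log V)^3/V \ll V(\log V)^3/M^7
\]
edges. A vertex belongs to $O(\log V)$ pairs $(k,p)$, at most two for each of its prime factors. By \eqref{equation:size-of-M}, the maximum degree of the multigraph is thus $\Delta \ll V/M^6$.

Call an integer $t$ \emph{allowed} for an edge of type $(k,p)$ if it is prime to $k(k-1)p$ and
\[
\frac{kp}{\sigma+M} \leq t \leq \frac{(k-1)p}{\sigma}.
\]
This interval has length
\[
\frac{kp}{\sigma}\Big(\frac{1}{M^2+1}-\frac1k\Big) \geq \frac{V}{8M^5}.
\]
Since $k(k-1)p \leq V^2$, \eqref{equation:coprime-count} gives $\gg V/(M^5\log V)$ allowed integers. This exceeds $2\Delta$. So we can greedily give each edge an allowed $t$ in such a way that edges sharing a vertex receive different values.

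To an edge attach the fractions $kp/t$ and $(k-1)p/t$. They lie in $J$, are in lowest terms, and have numerators at most $V/2$. By the choice of the $t$, all these fractions are distinct. Name them $s_i,s_i'$ in this order if $\beta_k>0$, and in the opposite order if $\beta_k<0$. Then $\prod_i s_i/s_i'=\rho$.
\end{proof}

\section{An approximate solution}
\label{section:approximate}

This section constructs the polynomial to which the corrections will be applied.

\begin{proposition}
\label{proposition:approximate}
There are an integer $V$ with $d^{1/3} \leq V \leq d$, and a set $A \subset \bq \setminus \bz$ of exactly $d$ elements, with the following properties.
\begin{enumerate}
\item A rational number in $(-1,j)$ with denominator at most $V$ lies in $A$ if and only if it lies in $\Omega$.
\item For each $b \in B$, the number $|f_A(b)/f_A(0)|$ is $V$-small.
\end{enumerate}
\end{proposition}

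We will take $A=A_0\sqcup A_1\sqcup A_2$. The set $A_0$ is a stretch of $\Omega$, the set $A_1$ balances the large primes, and $A_2$ adjusts the cardinality. For a finite set $A' \subset \bq\setminus\bz$, put
\[
N_{A'}(b) := \prod_{a \in A'}\num(a-b).
\]
Since $a$ and $a-b$ have the same denominator, $|f_A(b)/f_A(0)|=N_A(b)/N_A(0)$. We will use repeatedly that $\sum_{m \leq H}\ord_q(m) \leq H/(q-1)$.

\subsection{The periodic part}
Put $L := M^{10}$. For an integer $V \geq 1$, let $A_0$ be the set of rationals in $\Omega \cap (-L,L)$ with denominator at most $V$, and put
\[
W := j^5V^2/L, \qquad U := LV.
\]
We choose $V$ as large as possible subject to $|A_0|+W \leq d$. Then $j^5V^2/L \leq d \leq 3L(V+1)^2$, so $V=d^{1/2+o(1)}$. Replacing $V$ by $V+1$ increases $|A_0|+W$ by at most $4L(V+1)$, which is at most $W$. Hence
\begin{equation}
\label{equation:room}
W \leq d-|A_0| \leq 2W.
\end{equation}
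Let $y$ and $E$ be as in Definition~\ref{definition:small}, and write
\[
w_{b,q} := \ord_q\big(N_{A_0}(b)/N_{A_0}(0)\big).
\]

\begin{lemma}
\label{lemma:boundary}
Let $b \in B$.
\begin{enumerate}
\item For $q \leq y$ we have $|w_{b,q}| \ll j^2V^2/(Lq)$.
\item For $p>y$ we have $|w_{b,p}| \leq V$, and $w_{b,p}=0$ if $p>2U$.
\item We have $\sum_{p>y}|w_{b,p}| \ll j^2V^2/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
By periodicity, $A_0-b$ is obtained from $A_0$ by adding the relevant points of $(-L-b,-L)$ and removing those of $(L-b,L)$. Put
\[
S^+ := (-\Omega)\cap(L,L+b), \qquad S^- := \Omega\cap(L-b,L).
\]
Each of these sets is a union of at most $jM$ intervals, of total length $b\mu \leq 1$. For $m \geq 1$, let $n^\pm(m)$ count the positive integers $v \leq V$ prime to $m$ with $m/v \in S^\pm$. Then
\[
N_{A_0}(b)/N_{A_0}(0)=\prod_{m \geq 1}m^{e(m)}, \qquad e(m) := n^+(m)-n^-(m).
\]

Suppose $m \leq (L-j)V$. Then the condition $v \leq V$ is automatic. The real $v$ with $m/v \in S^\pm$ form at most $jM$ intervals, of total length
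\[
m\int_{S^\pm}\frac{dz}{z^2}=\frac{mb\mu}{L^2}\big(1+O(j/L)\big).
\]
By \eqref{equation:coprime-count}, the main terms of $n^+(m)$ and $n^-(m)$ agree, and
\[
|e(m)| \ll jm/L^3+jM\tau(m) \ll jV/L^2.
\]
If $(L-j)V<m \leq (L+j)V$, then $v$ lies between $m/(L+j)$ and $m/(L-j)$, so $|e(m)| \ll jV/L$. If $m>(L+j)V$, then $e(m)=0$.

For any prime $q$, these bounds give
\[
|w_{b,q}| \ll \frac{jV}{L^2}\cdot\frac{LV}{q}+\frac{jV}{L}\Big(\frac{jV}{q}+\log V\Big).
\]
If $q \leq y$, then $\log V \leq M^3 \leq V/q$, which proves (1). If $q>y$, the right side is $O(j^2M^3V/L)$, which is at most $V$. As $(L+j)V \leq 2U$, this proves (2). Finally, $y^2>2U$, so each $m \leq 2U$ has at most one prime factor above $y$, counted with multiplicity. Hence the sum in (3) is at most $\sum_m|e(m)| \ll j^2V^2/L$.
\end{proof}

\subsection{Balancing the large primes}
\label{subsection:large-primes}
We will use the Brun--Titchmarsh inequality \cite{MV}: for $x>k$, a reduced residue class modulo $k$ contains at most $2x/(\varphi(k)\log(x/k))$ primes up to $x$.

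\begin{lemma}
\label{lemma:smooth-values}
Suppose $c$ is small enough, and let $p$ be a prime with $y<p \leq 2U$. There are at most $U/10$ positive integers $v \leq U$ with $p \nmid v$ such that $p+hv$ has a prime factor above $y$ for some $h$ with $0<|h|<j$.
\end{lemma}
\begin{proof}
Fix $h$. Since $p>j$, the number $p+hv$ is nonzero. Suppose $|p+hv|=gq$ with $q>y$ prime. Then $gq \leq 3|h|U$, so $g \leq 3jU/y=3jM^{13}$. Any common factor of $g$ and $h$ divides $p$, so $g$ is prime to $h$.

For fixed $g$ and a fixed sign of $p+hv$, the prime $q$ determines $v$. It lies in a fixed reduced class modulo $|h|$ and is at most $3|h|U/g$. Moreover $3U/g \geq y/j \geq V^{1/2}$. By Brun--Titchmarsh, the number of $v$ for this $h$ is
\[
\ll \sum_{g \leq 3jM^{13}}\frac{|h|}{\varphi(|h|)}\cdot\frac{U}{g\log V} \ll \frac{|h|}{\varphi(|h|)}\cdot\frac{U\log M}{\log d}.
\]
Since $\sum_{0<h<j}h/\varphi(h) \ll j$, the total is $\ll Uj\log M/\log d \ll cU$, by \eqref{equation:size-of-M}. The implied constant is absolute, so a suitable choice of $c$ proves the lemma.
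\end{proof}

We now fix such a value of $c$.

\begin{lemma}
\label{lemma:A1}
There is a set $A_1$ of at most $W$ rationals, all with denominator greater than $V$, with the following properties.
\begin{enumerate}
\item For each $p>y$, the valuation $\ord_pN_{A_0\cup A_1}(b)$ is independent of $b \in B$.
\item For each $q \leq y$ and $b \in B$, we have $\ord_qN_{A_1}(b) \ll j^3W/q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p>y$ and $b \in B$, put $\lambda_{b,p} := \max_{b' \in B}w_{b',p}-w_{b,p} \geq 0$. By Lemma~\ref{lemma:boundary}, we have $\lambda_{b,p} \leq 2V$, and $\lambda_{b,p}=0$ for $p>2U$. The same lemma gives
\[
\sum_{b,p}\lambda_{b,p} \leq 2j\sum_{b,p}|w_{b,p}| \ll j^4V^2/L,
\]
so this sum is at most $W$.

For each pair $(b,p)$ we choose $\lambda_{b,p}$ points of the form $a=b+p/v$, one at a time, where $v \leq U$ is a positive integer not divisible by $p$. For such a point, $\num(a-b)=p$. The other numerators $\num(a-b')=|p+(b-b')v|$, for $b' \in B\setminus\{b\}$, will be called its \emph{side values}. They are positive and at most $2jU$. Put $T := \lceil 20j^2W/U\rceil$. At each step we require that
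\begin{enumerate}
\item[(a)] $v>V$, $p \nmid v$, and $v$ has not yet been used for this pair $(b,p)$;
\item[(b)] no side value has a prime factor above $y$;
\item[(c)] no side value has already occurred $T$ or more times as a side value of earlier points.
\end{enumerate}
Condition (a) excludes at most $3V+U/y \leq U/10$ values of $v$. By Lemma~\ref{lemma:smooth-values}, condition (b) excludes at most $U/10$ more. At most $jW/T$ integers have already occurred $T$ times, and each of them excludes at most $2j$ values of $v$. So (c) excludes at most $U/10$ values. A choice is therefore always possible.

The chosen points are distinct. Indeed, by (b), $b$ is the only element of $B$ for which $\num(a-b)$ has a prime factor above $y$. So $a$ determines $(b,p,v)$, and (a) prevents repetition. Let $A_1$ be the set of these points. It is disjoint from $A_0$ because its denominators exceed $V$. By (b), we have $\ord_pN_{A_1}(b)=\lambda_{b,p}$ for $p>y$, which gives (1).

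An integer occurs at most twice among the side values of one point. By (c), it occurs at most $T+1$ times overall. As $W \geq U$, for $q \leq y$ we get
\[
\ord_qN_{A_1}(b) \leq (T+1)\frac{2jU}{q-1} \ll \frac{j^3W}{q}. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{proposition:approximate}}
By \eqref{equation:room}, the number $d-|A_0|-|A_1|$ lies between $0$ and $2W$. Put $V_1 := 4\sqrt W$. The interval $(j+\frac14,j+\frac34)$ contains
\[
\Big(\frac{3}{2\pi^2}+o(1)\Big)V_1^2>2W
\]
rationals with denominator at most $V_1$. Let $A_2$ consist of exactly $d-|A_0|-|A_1|$ of them. This interval misses $\Omega$, and $V_1 \leq V$, so $A_2$ is disjoint from $A_0$ and from $A_1$.

Put $A := A_0\cup A_1\cup A_2$. Then $|A|=d$ and $A$ contains no integer. Property (1) holds because $A_1$ has large denominators and $A_2$ misses $(-1,j)$.

For $a \in A_2$ and $b \in B$ we have $\num(a-b) \leq (j+1)V_1 \leq y$. For fixed $b$, each value occurs at most once for each denominator. So $N_{A_2}(b)$ has no prime factor above $y$, and
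\[
\ord_qN_{A_2}(b) \leq V_1\cdot\frac{(j+1)V_1}{q-1} \ll \frac{jW}{q}.
\]
Together with Lemmas~\ref{lemma:boundary} and~\ref{lemma:A1}, this shows that $N_A(b)/N_A(0)$ involves only primes $q \leq y$, with exponents
\[
\ll \frac{j^3W}{q}=\frac{j^8}{M}\cdot\frac{E}{q}.
\]
Since $j^8 \leq M^{1/2}$, these exponents are at most $E/q$ in absolute value. This proves (2). \qed

\section{The construction in large degree}
\label{section:conclusion}

\subsection{Proof of Theorem~\ref{theorem:split-polynomials}}
Take $V$ and $A$ from Proposition~\ref{proposition:approximate}. For each $b \in B$, the number $|f_A(0)/f_A(b)|$ is $V$-small. By Proposition~\ref{proposition:fractions}, we can write
\[
\left|\frac{f_A(0)}{f_A(b)}\right|=\prod_i\frac{s_{b,i}}{s'_{b,i}},
\]
where for each fixed $b$ the $s_{b,i}$ and $s'_{b,i}$ are distinct elements of $J$ with numerators at most $V/2$. Define
\[
R := \prod_{b \in B}\prod_iR_{b,s_{b,i},s'_{b,i}}, \qquad F := f_AR.
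\]

By Lemma~\ref{lemma:location}, the zeros and poles of all the factors of $R$ are pairwise distinct rationals in $(-1,j)$, with denominators at most $V$. The poles lie in $\Omega$ and the zeros do not. By Proposition~\ref{proposition:approximate}(1), the poles therefore lie in $A$ and the zeros do not. Since $R$ has equally many zeros and poles, $F$ is a polynomial of degree $d$ with $d$ distinct rational roots.

By Lemma~\ref{lemma:values-of-R}, there is a constant $C>0$ such that $|R(b)|=C\prod_i s_{b,i}/s'_{b,i}$ for all $b \in B$. Hence $|F(b)|=C|f_A(0)|$ for all $b \in B$. So $F$ takes one nonzero value at $j/2$ or more points of $B$. Dividing $F$ by that value gives the required $f$. \qed

\subsection{Proof of Theorem~\ref{theorem:main}(3)}
The polynomial just constructed has $\nu(f) \geq d+j/2$. By Lemma~\ref{lemma:signatures} and Theorem~\ref{theorem:criterion}, we obtain infinitely many fields of each required signature with $\rk_n\cl(K) \geq r_2+j/2-1$. Neither $f$ nor $j$ depends on $n$. \qed

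\subsection{Examples}
We end by writing out the smallest case of each of the two constructions.

\begin{example}
Take $f=(x-1)(x-5)(x-6)/12$, so that $f-1=(x-2)(x-3)(x-7)/12$. Here $N=n$ and $S=\{2,3,5\}$. The fields are generated by a root $\theta$ of
\[
(x-1)(x-5)(x-6)=s_0^n\,(x-2)(x-3)(x-7),
\]
where $s_0 \in \bq$ is close to $1$ in $\br$, $\bq_2$, $\bq_3$ and $\bq_5$, and lies outside a thin set. They are complex cubic fields. The elements $(\theta-a)/(\theta-1)$ for $a \in \{2,3,5,6\}$ generate $n$th powers of ideals, and are independent modulo $n$th powers and $\pm1$. The unit rank is $1$, so $\cl(\bq(\theta))$ contains $(\bz/n\bz)^3$.
\end{example}

\begin{example}
A switching set for the directions $h=\pm1$ is given by $(0,0)$ and $(3,-1)$ with sign $+1$, and $(1,1)$ and $(2,-2)$ with sign $-1$. The function of Definition~\ref{definition:R} is then
\[
\Phi_{0,s}(x)=\frac{x-\frac{3}{s-1}}{\big(x-\frac{1}{s+1}\big)\big(x-\frac{2}{s-2}\big)}.
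\]
With $D(s)=(s+1)(s-2)/(s-1)$, its values at $-1,0,1$ are $-D(s)/s$, $-\frac32D(s)$ and $D(s)/s$. So varying $s$ changes the value at $0$ relative to the other two, while their ratio stays fixed.
\end{example}

\end{document}
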